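\documentclass[11pt,reqno]{amsproc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lm}{Lemma}[section]
\newtheorem*{tm*}{Theorem}
\newtheorem*{mtm}{Main Theorem}
\newtheorem*{cl*}{Corollary}
\theoremstyle{definition}
\newtheorem*{df}{Definition}
\theoremstyle{remark}
\newtheorem*{rk}{Remark}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\newcommand{\E}{\mathrm E}
\newcommand{\K}{\mathrm K}
\newcommand{\m}{\mathfrak m}
\newcommand{\inv}{^{-1}}
\renewcommand{\theenumi}{\alph{enumi}}
\renewcommand{\labelenumi}{{\rm\theenumi)}}

\begin{document}

\title[A tameness criterion]{A tameness criterion for free metabelian Lie algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that free metabelian Lie algebras of all finite ranks $n\geq4$ have wild automorphisms. Apart from rank $4$ in characteristic $3$, an automorphism is tame if and only if a $\K$-theoretic invariant with values in $\Lambda^2k^n$ vanishes on it.
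\end{abstract}

\maketitle

\section*{Introduction}

Our aim is to solve the tame generators problem for free metabelian Lie algebras of rank at least four. Let $L_n$ be the free Lie algebra on $x_1,\ldots,x_n$ and $M_n=L_n/L_n''$. An automorphism of $M_n$ is {\it elementary} if it adds to one generator a Lie polynomial in the others and fixes those others. Products of linear and elementary automorphisms are {\it tame}, and the remaining automorphisms are {\it wild}. Over a field, the tame automorphisms are exactly those that lift to automorphisms of $L_n$~\cite{Co}. For groups the lifting problem has a classical answer (see~\cite{BM,Ro}).

\begin{tm*}[Bachmuth--Mochizuki, Roman'kov]
For $n\geq4$, every automorphism of the free metabelian group of rank $n$ is induced by an automorphism of the free group.
\end{tm*}

Wild automorphisms of $M_2$ go back to Shmel'kin~\cite{Sh}. It was stated in~\cite{BN} that non-trivial inner automorphisms of $M_n$ are wild for all $n$, but Umirbaev~\cite{U1} showed that many of them are tame, which reopened the question. He also proved the following (see~\cite{U2}).

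\begin{tm*}[Umirbaev]
Let $n\geq4$, and for $n=4$ let the ground field have characteristic other than $3$. Then $\Aut M_n$ is generated by the linear automorphisms together with one quadratic and one cubic automorphism.
\end{tm*}

To our knowledge, it has remained open whether $M_n$ has any wild automorphism for $n\geq4$. The usual test for wildness takes the trace of a Jacobian matrix in a nilpotent quotient~\cite{BGLM}. No such test can work here: in characteristic zero, Bryant and Drensky~\cite{BD} proved that tame automorphisms approximate every automorphism of $M_n$, $n\geq4$, to any finite order.

We show that the answer for Lie algebras is opposite to the answer for groups, and we determine the tame subgroup.

\begin{mtm}
Let $k$ be a field or a principal ideal domain, $n\geq2$, and $V=kx_1\oplus\ldots\oplus kx_n$. There is a crossed homomorphism $\chi\colon\Aut M_n\to\Lambda^2V$ with the following properties.
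\begin{enumerate}
\item It vanishes on tame automorphisms. For $n\geq3$ it takes the value $x_2\wedge x_3$ on the automorphism
$$x_1\mapsto x_1+[x_1,[x_2,x_3]],\qquad x_i\mapsto x_i\quad(i>1),$$
which is therefore wild.
\item Let $n\geq5$, or let $n=4$ and $3\in k^\times$. Then $\varphi\in\Aut M_n$ is tame if and only if $\chi(\varphi)=0$. Among the automorphisms identical on $M_n/M_n'$, the tame ones form a normal subgroup with quotient $\Lambda^2V$.
\end{enumerate}
\end{mtm}

Whether part b) holds for $n=4$ and $3\notin k^\times$ is not decided here.

\begin{cl*}
For any $n\geq2$, an automorphism $\varphi$ of $M_n$ becomes tame after adding new fixed generators if and only if $\chi(\varphi)=0$. Under the assumptions of {\rm b)}, an inner automorphism $1+\ad u$, $u\in M_n'$, is tame if and only if $(n-1)u$ has no quadratic term.
\end{cl*}

Our use of transvections has a parallel in the $\K_2$-analogue of Serre's problem, as treated by Tulenbaev~\cite{Tu} and Lavrenov~\cite{La} after van der Kallen~\cite{vdK}. They carry the relative group of a split ideal from a principal localisation back to the ring. To do so, they cut transvections attached to a non-unimodular vector into Koszul pieces with zero coordinates, and compare different ways of cutting. Here the non-unimodular vector is the row $(x_1,\ldots,x_n)$, whose stabiliser is the group of automorphisms identical on $M_n/M_n'$. The obstruction $\chi$ appears when matrices are lifted through the Steinberg group.

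In Section~1 we describe this stabiliser and find many tame transvections in it. Section~2 embeds relative elementary groups into it and computes them modulo tame automorphisms. In Section~3 we derive the Main Theorem from a lemma asserting the existence of $\chi$. That lemma is proved in Section~4.

\section{Absolute groups}

Throughout, $k$ is a field or a principal ideal domain, $L=L_n$ and $M=M_n$. Let $A$ be the tensor algebra of $V$, let $R=k[x_1,\ldots,x_n]$, and let $\m\trianglelefteq R$ be generated by the variables. We write $e_i$ for the basis columns, $e_i^*$ for the basis rows, and $x$ for the row $(x_1,\ldots,x_n)$. In a group, $[g,h]=ghg\inv h\inv$.

Each $f\in A$ without constant term is uniquely of the form $\sum x_i\,\partial_if$. The column $\partial f$ of these Fox derivatives satisfies
\begin{equation}\tag{F1}
\partial[f,g]=\partial(f)\,g-\partial(g)\,f.
\end{equation}
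An endomorphism $\Phi$ of $L$ extends to $A$. Its {\it Jacobian matrix} $J(\Phi)$ has columns $\partial\Phi(x_j)$, so that $\Phi(x)=xJ(\Phi)$. Hence
\begin{equation}\tag{F2}
J(\Phi\Psi)=J(\Phi)\cdot\Phi(J(\Psi)).
\end{equation}

Until Section~4 we replace derivatives by their images in $R$. Then $\partial$ kills $L''$ and is defined on $M$. The ideal $M'$ is an $R$-module via $u\cdot x_i=[u,x_i]$, and $\partial$ is $R$-linear on it by F1. Put
$$\kappa_{ij}=\partial[x_i,x_j]=e_ix_j-e_jx_i,\qquad \Omega=\{v\in R^n\mid xv=0\}.$$
By exactness of the Koszul complex, $\Omega$ is generated by the $\kappa_{ij}$, with defining relations $\kappa_{ii}=0$, $\kappa_{ji}=-\kappa_{ij}$ and
\begin{equation}\tag{F3}
\kappa_{ij}x_m=\kappa_{mj}x_i+\kappa_{im}x_j.
\end{equation}
The generators $[x_i,x_j]$ of $M'$ satisfy the same relations, so $\partial\colon M'\to\Omega$ is an isomorphism. By F2, the map $J$ identifies the group of automorphisms identical on $M/M'$ with
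$$H=\{g\in\GL_n(R)\mid xg=x\}.$$
Every $g\in H$ is congruent to $1$ modulo $\m$, so $\det g=1$. Let $T\leq H$ be the subgroup of tame elements, and let $H_d=\{g\in H\mid g\equiv1\bmod\m^d\}$.

A linear automorphism $\alpha$ with matrix $a$ normalises $H$ and $T$, acting by $g\mapsto a\,\alpha(g)\,a\inv$. We mostly use $\alpha_{cb}(\lambda)$, which sends $x_c$ to $x_c+\lambda x_b$ and fixes the other generators. On columns and rows it gives
$$e_c\mapsto e_c+\lambda e_b,\qquad\kappa_{cj}\mapsto\kappa_{cj}+\lambda\kappa_{bj}\ \ (j\neq c),\qquad e_b^*\mapsto e_b^*-\lambda e_c^*,\qquad x\mapsto x.$$
It fixes the other $e_i$ and $e_i^*$, and the $\kappa_{ij}$ with $i,j\neq c$.

\begin{df}
For a column $v$ and a row $w$ with $wv=0$, put $\tau(v,w)=1+vw$. This transvection lies in $H$ if $v\in\Omega$. For distinct $i,j,b$ and $f\in R$, put $X_{ij}^b(f)=\tau(\kappa_{ij}f,e_b^*)$.
\end{df}

The following identities hold whenever their left hand sides are defined.
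\begin{align}
&\tau(v,w)\,\tau(v,w')=\tau(v,w+w'),\tag{T1}\\
&\tau(v,w)\,\tau(v',w)=\tau(v+v',w),\tag{T2}\\
&g\,\tau(v,w)\,g\inv=\tau(gv,wg\inv),\tag{T3}\\
&[\tau(v,w),\tau(v',w')]=\tau\big(v,(wv')w'\big)\quad\text{if }w'v=0.\tag{T4}
\end{align}
The first three are immediate, and T4 follows from T3 and T2.

The automorphism $X_{ij}^b(f)$ adds $[x_i,x_j]\cdot f$ to $x_b$. It is elementary if $f$ does not involve $x_b$. For the rest of this section and in Section~2, {\it assume that $n\geq5$, or that $n=4$ and $3\in k^\times$.} The next lemma is essentially due to Umirbaev~\cite{U1,U2}.

\begin{lm}\label{chein}
Let $i,j,b,c$ be distinct, $f\in R$ and $\lambda\in k$.
\begin{enumerate}
\item If the monomial $x_b$ has coefficient zero in $f$, then $X_{ij}^b(f)\in T$.
\item One has $X_{ij}^b(\lambda x_b)\,X_{ij}^c(-\lambda x_c)\in T$.
\end{enumerate}
\end{lm}
\begin{proof}
Fix $b$. By T2, the columns $v\in\Omega$ with $v_b=0$ and $\tau(v,e_b^*)\in T$ form an additive group $P$. It contains the constant multiples of $\kappa_{ij}$. We first show that $\kappa_{ij}x_mR\subseteq P$ for all $i,j,m\neq b$.

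Suppose there is an index $l\notin\{i,j,m,b\}$. By T4,
$$X_{ij}^b(x_mx_b^sf')=[X_{ij}^l(x_b^s),\,X_{lm}^b(f')].$$
Both arguments are elementary when $f'$ does not involve $x_b$, and the inclusion follows. Otherwise $n=4$ and $i,j,m,b$ are distinct. Applying $\alpha_{im}(1)$ to $\kappa_{ij}x_iR\subseteq P$ gives $(\kappa_{ij}+\kappa_{mj})(x_i+x_m)R\subseteq P$. Remove the terms already known to lie in $P$, and then repeat with $i$ and $j$ interchanged. We obtain
$$(\kappa_{ij}x_m+\kappa_{mj}x_i)R\subseteq P,\qquad(\kappa_{ij}x_m+\kappa_{im}x_j)R\subseteq P.$$
By F3 these two columns add up to $3\kappa_{ij}x_m$, and $3$ is invertible.

It remains to treat powers of $x_b$. For $s\geq1$ put $F=\lambda(x_c+x_b)x_b^{s-1}$. Conjugating the tame element $X_{ij}^b(\lambda x_cx_b^{s-1})$ by $\alpha_{cb}(1)$, we get
$$\tau(\kappa_{ij}F,\,e_b^*-e_c^*)=X_{ij}^b(F)\,X_{ij}^c(-F)\in T.$$
Expand the right hand side into four commuting factors, one for each monomial. If $s\geq2$, all of them except $X_{ij}^b(\lambda x_b^s)$ are already known to be tame, and a) follows. If $s=1$, removing the two elementary factors gives b).
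\end{proof}

We also need the first two steps of the density theorem of~\cite{BD}, over our ring $k$.

\begin{lm}\label{dense}
One has $H=TH_3$.
\end{lm}
\begin{proof}
Let $d\in\{1,2\}$, and let $N$ be the additive group of matrices which are homogeneous of degree $d$ and have columns in $\Omega$. Taking the component of degree $d$ is a homomorphism $H_d\to N$ with kernel $H_{d+1}$. Its values have trace zero, because $\det g=1$. Let $N'$ be the image of $T\cap H_d$. It suffices to prove that the trace is injective on $N/N'$. Below, $\equiv$ is congruence modulo $N'$. Note that $N'$ is stable under linear automorphisms.

The group $N$ is generated by the matrices $f\kappa_{ij}e_b^*$ with $f$ homogeneous of degree $d-1$. Call such a generator {\it simple} if $b\notin\{i,j\}$. For distinct $j,b,c$, the image of a suitable simple generator under $\alpha_{cb}(1)$ is $f(\kappa_{cj}+\kappa_{bj})(e_b^*-e_c^*)$. Two of its four terms are simple. Thus
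\begin{equation}\tag{$*$}
f\kappa_{bj}e_b^*\equiv f\kappa_{cj}e_c^*
\end{equation}
whenever the three simple generators involved lie in $N'$. By Lemma~\ref{chein} this is so if $f$ involves neither $x_b$ nor $x_c$.

For $d=1$ all simple generators lie in $N'$. Hence $N/N'$ is generated by the classes of $\lambda\kappa_{cj}e_c^*$, which do not depend on $c$ and have trace $\lambda x_j$. This settles the case $d=1$.

Let $d=2$ and let $j,l,b,c$ be distinct. The quadratic component of $[X_{cj}^b(\lambda),X_{bl}^c(1)]$, together with $(*)$, gives
\begin{equation}\tag{$**$}
\lambda x_l\kappa_{cj}e_c^*\equiv\lambda x_j\kappa_{bl}e_b^*\equiv\lambda x_j\kappa_{cl}e_c^*.
\end{equation}
By F3 it follows that $\lambda x_c\kappa_{lj}e_c^*\equiv0$. In view of Lemma~\ref{chein}, all simple generators now lie in $N'$, and $(*)$ holds for every linear form $f$. So $N/N'$ is generated by the classes of $\lambda x_l\kappa_{cj}e_c^*$, where now only $c\neq j$ is required. They do not depend on $c$, are symmetric in $j,l$ by $(**)$, and have trace $\lambda x_jx_l$. Hence the trace is injective.
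\end{proof}

\section{Relative groups}

Fix an index $r$. Put $t=x_r$ and $I=\{1,\ldots,n\}\setminus\{r\}$, and let $x_I$ be the row $(x_a)_{a\in I}$. After inverting $t$ the row $x$ becomes unimodular, and its stabiliser becomes an affine group of rank $n-1$. The relative group of level $t$ can be brought back from this localisation to $H$. Indeed, listing the index $r$ last, we have an injective homomorphism
$$\gamma\mapsto\begin{pmatrix}\gamma&0\\ t\inv x_I(1-\gamma)&1\end{pmatrix}$$
from $\{\gamma\in\SL_{n-1}(R)\mid x_I\gamma\equiv x_I\bmod t\}$ onto the stabiliser of $e_r$ in $H$. We call $\gamma$ the {\it block} of its image. In this section we identify the two.

\begin{df}
Let $S=S_r\leq H$ be the group of blocks $\gamma\in\SL_{n-1}(R)$ with $\gamma\equiv1\bmod t$. Let $U\leq S$ be generated by the elementary matrices
$$E_{ab}(tf)=1+tfe_ae_b^*=X_{ar}^b(f),\qquad a\neq b\in I,\ f\in R.$$
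For $p\in tR$ and $g\in R$ put $z_{ab}(p,g)=1+p(e_a+ge_b)(e_b^*-ge_a^*)$.
\end{df}

\begin{lm}\label{known}
The group $S$ is generated by the $z_{ab}(p,g)$, and $[S,S]=[U,U]$.
\end{lm}
\begin{proof}
Put $m=n-1\geq3$. By Suslin's theorem~\cite{Su}, $\SL_m(R)=\SL_m(k)\E_m(R)$. Setting all variables equal to zero, we see that $S\leq\E_m(R)$. Since $R\to R/tR$ splits, $S$ equals the relative elementary group $\E_m(R,tR)$, the normal closure of $U$ in $\E_m(R)$.

Now we use two facts about an ideal $\mathfrak a$ of a commutative ring, valid for $m\geq3$. The group $\E_m(R,\mathfrak a)$ is generated by the $z_{ab}(p,g)$ with $p\in\mathfrak a$ and $g\in R$~\cite{VS}. Its commutator subgroup equals that of the group generated by the $E_{ab}(p)$, $p\in\mathfrak a$~\cite{VZ}.
\end{proof}

For $a\in I$, let $U_a$ be the abelian group of the matrices $1+e_aw$, where the row $w$ has entries in $tR$ and $w_a=0$. Let $Q_a\leq U_a$ be defined by the condition that the coefficients of $tx_b$ in $w_b$, $b\in I$, add up to zero. Then for any fixed $b\neq a$,
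\begin{equation}\tag{Q}
U_a=Q_a\cdot\{E_{ab}(\lambda tx_b)\mid\lambda\in k\}.
\end{equation}
Let $Q$ be generated by all the $Q_a$. By Lemma~\ref{chein}, $Q\leq T$.

\begin{lm}\label{comm}
The subgroup $Q$ is normal in $U$, and $U/Q$ is abelian. In particular, $[S,S]\leq T$.
\end{lm}
\begin{proof}
Take $a\neq a'$ in $I$ and choose $b\in I\setminus\{a,a'\}$. For $q=\lambda tx_b$ and $y=1+e_{a'}w\in U_{a'}$, T3 gives
$$E_{ab}(q)\,y\,E_{ab}(q)\inv=y\,E_{a'b}(-w_aq).$$
The last factor lies in $Q_{a'}$, since $w_aq\in t^2R$. By (Q), every element of $U_a$ therefore conjugates $Q_{a'}$ into $Q$. It also centralises $Q_a$. Thus $Q$ is normal, and the same formula shows that $U_a$ and $U_{a'}$ commute modulo $Q$. The last claim follows from Lemma~\ref{known}.
\end{proof}

By Lemma~\ref{known}, $S/U$ is an abelian group. We write it additively and let $\zeta_{ab}(p,g)$ be the class of $z_{ab}(p,g)$. As in~\cite[Section~4]{La}, we obtain relations by cutting one transvection in two ways.

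\begin{lm}\label{zeta}
For distinct $a,b,c\in I$, for $p,p'\in tR$ and $g,g'\in R$, one has
\begin{align}
&\zeta_{ab}(p+p',g)=\zeta_{ab}(p,g)+\zeta_{ab}(p',g),\tag{Z1}\\
&\zeta_{ac}(p,gg')=\zeta_{ab}(pg',g)+\zeta_{bc}(pg,g'),\tag{Z2}\\
&\zeta_{ab}(p,g+g')=\zeta_{ab}(p,g)+\zeta_{cb}(p,g')+\zeta_{ac}(pg',1).\tag{Z3}
\end{align}
\end{lm}
\begin{proof}
Z1 is a case of T2. Next, let $wu=0$. By T1 and T2, if one of $u,w$ has a zero coordinate, then replacing the same coordinate of the other by zero does not change the class of $\tau(pu,w)$ in $S/U$.

For Z2, take $u=e_a+ge_b+gg'e_c$ and apply T1 to the decomposition
$$e_c^*-gg'e_a^*=g'(e_b^*-ge_a^*)+(e_c^*-g'e_b^*).$$
All three rows annihilate $u$, and the classes of the three transvections are the three terms of Z2.

For Z3, take $u=(e_a+ge_b)+(e_c+g'e_b)$ and $w=e_b^*-ge_a^*-g'e_c^*$. By T2, the class of $\tau(pu,w)$ is $\zeta_{ab}(p,g)+\zeta_{cb}(p,g')$. Now apply T1 to
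$$e_b^*-(g+g')e_a^*=w+g'(e_c^*-e_a^*).\qedhere$$
\end{proof}

\begin{lm}\label{relative}
For each $a\in I$ choose $b(a)\in I\setminus\{a\}$. Every $s\in S_r$ can be written as
$$s=s'\prod_{a\in I}X_{ar}^{b(a)}\big(\lambda_ax_{b(a)}\big),\qquad s'\in T,\ \lambda_a\in k.$$
\end{lm}
\begin{proof}
By (Q) and Lemma~\ref{comm}, it suffices to prove that $S=(S\cap T)U$. From now on, regard $\zeta_{ab}(p,g)$ as an element of $S/(S\cap T)U$. Let $\Sigma$ be the set of those $g\in R$ for which $\zeta_{ab}(p,g)=0$ for all $a,b,p$. By Lemma~\ref{known}, we have to show that $\Sigma=R$.

Let $\lambda\in k$ and let $a,b,c\in I$ be distinct. The automorphism $\alpha=\alpha_{ab}(\lambda)$ normalises $S$ and $T$, and conjugates $E_{ab}(p)$ to $z_{ab}(\alpha(p),\lambda)$. By (Q), $E_{ab}(p)\in Q\cdot E_{ac}(\mu tx_c)$ for some $\mu\in k$. Now $\alpha$ carries $Q$ into $S\cap T$, and carries $E_{ac}(\mu tx_c)$ to $E_{ac}(\mu tx_c)E_{bc}(\lambda\mu tx_c)\in U$. Hence $k\subseteq\Sigma$.

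It follows from Z2 and Z3 that $\Sigma$ is a $k$-subalgebra of $R$. Moreover, Z2 with $g=1$ or $g'=1$ shows that $\zeta_{ab}(p,g)$ does not depend on the pair $(a,b)$. We have $t\in\Sigma$, because $z_{ab}(p,t)=E_{ba}(t)E_{ab}(p)E_{ba}(-t)\in U$.

Finally, let $i\in I$, and let $p\in tR$ be a scalar multiple of a monomial. Choose distinct $a,b\in I\setminus\{i\}$. After interchanging them if necessary, $E_{ab}(p)$ is tame by Lemma~\ref{chein}. Its conjugate by the elementary automorphism $X_{bi}^a(1)$ is
$$1+p\,(e_a+x_ie_b-x_be_i)(e_b^*-x_ie_a^*)\in S\cap T.$$
The class of this matrix is $\zeta_{ab}(p,x_i)$. By Z1, $x_i\in\Sigma$.
\end{proof}

\section{Tameness criterion}

Here we deduce the Main Theorem from the following lemma, whose proof is postponed to Section~4. Write $\bar\varphi\in\GL(V)$ for the linear part of $\varphi\in\Aut M$, and put $V_r=kx_1\oplus\ldots\oplus kx_r$. We identify the quadratic component of $M$ with $\Lambda^2V$ via $[x_i,x_j]\mapsto x_i\wedge x_j$.

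\begin{lm}[The invariant]\label{chi}
For every $n\geq2$ there is a map $\chi\colon\Aut M\to\Lambda^2V$, unchanged by adding new fixed generators, such that
\begin{align}
&\chi(\varphi\psi)=\chi(\varphi)+(\Lambda^2\bar\varphi)\,\chi(\psi),\tag{C1}\\
&\chi(\varphi)=0\ \text{ for tame }\varphi,\tag{C2}\\
&\chi\big(X_{ij}^b(\lambda x_b)\big)=-\lambda\,x_i\wedge x_j,\tag{C3}\\
&\chi(1+\ad u)=(1-n)u_2\ \text{ for $u\in M'$ with quadratic term $u_2$},\tag{C4}\\
&\chi(s)\in\Lambda^2V_r\ \text{ for $s\in S_r\cap H_3$ with block over $k[x_1,\ldots,x_r]$}.\tag{C5}
\end{align}
\end{lm}

By C1, the restriction of $\chi$ to $H$ is a homomorphism. In the next three lemmas we again assume that $n\geq5$, or that $n=4$ and $3\in k^\times$.

\begin{lm}\label{onS}
If $s\in S_r$, then $\chi(s)\in V\wedge x_r$. If moreover $\chi(s)=0$, then $s$ is tame.
\end{lm}
\begin{proof}
In the notation of Lemma~\ref{relative}, $\chi(s)=-\sum_{a\neq r}\lambda_a\,x_a\wedge x_r$.
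\end{proof}

The Jacobian matrix of $1+\ad u$ is $\tau(\partial u,x)$. Thus C4 shows that $\chi(\tau(v,x))=0$ for $v\in\m\Omega$.

\begin{lm}\label{inner}
If $v\in\m\Omega$, then $\tau(v,x)$ is tame.
\end{lm}
\begin{proof}
By T2 we may take $v=\kappa_{ij}x_mf$. If $m\notin\{i,j\}$, then
$$\tau(v,x)=\tau(v,\,x-x_me_m^*)\,X_{ij}^m(x_m^2f).$$
The second factor is tame by Lemma~\ref{chein}, so $\chi$ vanishes on the first one. The first factor fixes $e_m$ and is congruent to $1$ modulo $x_m$. It therefore lies in $S_m$, and is tame by Lemma~\ref{onS}.

If $m\in\{i,j\}$, choose $l\notin\{i,j\}$. We know that $\tau(\kappa_{ij}x_lf,x)$ is tame for all $f$. Conjugating by $\alpha_{lm}(1)$, we see that $\tau(\kappa_{ij}(x_l+x_m)f,x)$ is tame for all $f$. Now use T2.
\end{proof}

Next we remove the variables one at a time, as Bachmuth and Mochizuki~\cite{BM} do for groups.

\begin{lm}\label{factor}
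Every $g\in H_3$ is a product $h_1s_1h_2s_2\cdots h_ns_n$, where $h_r\in T$, and $s_r\in S_r\cap H_3$ has its block over $k[x_1,\ldots,x_r]$.
\end{lm}
\begin{proof}
Suppose that $g\in H_3$ is congruent to $1$ modulo $(x_r,\ldots,x_n)$, which is automatic for $r=1$. It suffices to find $h\in T\cap H_3$, and $s$ as required of $s_r$, such that $s\inv h\inv g\equiv1$ modulo $(x_{r+1},\ldots,x_n)$. A bar will denote the substitution $x_{r+1}=\ldots=x_n=0$.

We have $\bar ge_r=e_r+x_ry$, where $y$ has entries in $\m^2\cap k[x_1,\ldots,x_r]$ and $\bar xy=0$. The first $r$ entries of $y$ form a syzygy of $x_1,\ldots,x_r$. Also, $\bar\kappa_{ji}=e_jx_i$ for $i\leq r<j$. Hence $y=\bar v$ for some $v=\sum_{i<j}\kappa_{ij}f_{ij}$ with $f_{ij}\in\m$. Let $v'$ be the sum of the terms with $r\notin\{i,j\}$, and put
$$h=\tau(v,x)\,\tau(-v',\,x-x_re_r^*)=\tau(v-v',\,x)\,\tau(v'x_r,\,e_r^*).$$
By Lemmas~\ref{inner} and~\ref{chein}, $h\in T\cap H_3$. The first expression shows that $he_r=e_r+x_rv$. Modulo $x_r$ the column $v-v'$ is a multiple of $e_r$. So the second expression shows that $h\equiv1\bmod x_r$ outside the $r$-th row, and the same is then true of $h\inv$.

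Consequently $\bar h\inv\bar g$ fixes $e_r$, and deleting its $r$-th row and column leaves a matrix $\gamma\in\SL_{n-1}(k[x_1,\ldots,x_r])$ with $\gamma\equiv1\bmod x_r\m^2$. Let $s\in S_r$ have block $\gamma$. Then $s\in H_3$. The matrices $\bar s$ and $\bar h\inv\bar g$ agree outside the $r$-th row, and both fix $\bar x$. Since $x_r$ is not a zero divisor, they are equal.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
The automorphism displayed in a) is $X_{23}^1(-x_1)$, so a) follows from C2 and C3.

For b), let $\chi(\varphi)=0$. Multiplying $\varphi$ on the left by a tame automorphism preserves this condition. By Lemma~\ref{dense} we may thus assume that $\varphi\in H_3$. Factor it as in Lemma~\ref{factor}. Then $\sum_r\chi(s_r)=0$. By Lemma~\ref{onS} and C5,
$$\chi(s_r)\in(V\wedge x_r)\cap\Lambda^2V_r=V_{r-1}\wedge x_r.$$
These submodules of $\Lambda^2V$ form a direct sum, so each $\chi(s_r)$ is zero. By Lemma~\ref{onS} every $s_r$ is tame, and hence so is $\varphi$. Finally, the homomorphism $\chi\colon H\to\Lambda^2V$ is onto by C3, and we have just shown that its kernel is $T$.
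\end{proof}

The first assertion of the Corollary follows by applying the Main Theorem in rank at least five, since new generators do not change $\chi$. The second follows from C4.

\section{The invariant}

It remains to prove Lemma~\ref{chi}. The point is that the Jacobian matrix of an automorphism of $M$ is defined over a ring slightly larger than $R$.

\begin{df}
Let $C$ be the kernel of $A\to R$, and let $\mathfrak n\trianglelefteq A$ be generated by $V$. Put
$$B=A/(\mathfrak nC+C\mathfrak n).$$
\end{df}

The ideal $C$ is generated in degree two, so $\mathfrak nC+C\mathfrak n$ is its part of degree at least three. Thus $B$ is graded, its component of degree two is $V\otimes V$, and its other components are those of $R$. The kernel $W$ of $B\to R$ has basis $[x_i,x_j]$, $i<j$, and we identify it with $\Lambda^2V$. It is annihilated by $\mathfrak n$ on both sides. In particular, $W^2=0$.

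Below, $\GL$, $\E$ and $\St$ are the stable general linear, elementary and Steinberg groups, and $[g]\in\K_1=\GL/\E$ is the class of a matrix $g$. Since $k$ is regular, the maps $\K_i(k)\to\K_i(R)$ are isomorphisms for $i=1,2$~\cite{Qu}.

\begin{lm}\label{kone}
For every $n\geq1$, the map $\K_1(k)\times W\to\K_1(B)$ sending $(a,w)$ to $a\cdot[1+w]$ is an isomorphism.
\end{lm}
\begin{proof}
If a matrix $Y$ has entries in $W$, then $1+Y$ is a product of elementary and diagonal matrices, and $[1+Y]=[1+\tr Y]$. Since $\K_1(R)=\K_1(k)$ and $\E(B)\to\E(R)$ is onto, our map is surjective.

As $k$ is a retract of $B$, injectivity means that $\mathrm{diag}(1+w,1,\ldots)\in\E(B)$ only for $w=0$. Let $D\leq\GL(B)$ consist of the matrices $1+Y$, where $Y$ has entries in $W$ and trace zero. Conjugation by $g\in\GL(B)$ acts on such $Y$ through the constant term of $g$, so $D$ is normal. Define a lifting map
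$$\sigma\colon\St(R)\to\GL(B)/D$$
by sending the Steinberg generator $y_{ij}(f)$ to $E_{ij}(\tilde f)D$, where $\tilde f\in B$ is any preimage of $f$. The choice does not matter, because $E_{ij}(W)\leq D$. The Steinberg relations hold for elementary matrices over $B$, and sums and products of preimages are preimages of sums and products. Hence $\sigma$ is a homomorphism.

Suppose that $\mathrm{diag}(1+w,1,\ldots)$ is a product of elementary matrices over $B$. Reducing their entries to $R$, we get a word in the Steinberg generators. It represents an element $\xi\in\K_2(R)$ with $\sigma(\xi)=\mathrm{diag}(1+w,1,\ldots)D$. But $\xi$ comes from $\K_2(k)$, and $\sigma$ is trivial there because $k$ is a subring of $B$. Therefore $\mathrm{diag}(1+w,1,\ldots)\in D$, that is, $w=0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{chi}]
If $f,g\in L'$, then $f,g\in C$, and the entries of $\partial f$ and $\partial g$ lie in $\mathfrak n$. By F1, both $L''$ and its derivatives vanish in $B$. So an endomorphism $\varphi$ of $M$ has a Jacobian matrix $J_B(\varphi)$ over $B$ and induces a $k$-algebra endomorphism $\varphi_B$ of $B$. Both are computed from any lift of $\varphi$ to an endomorphism of $L$. By F2,
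$$J_B(\varphi\psi)=J_B(\varphi)\cdot\varphi_B(J_B(\psi)).$$
In particular, $J_B(\varphi)$ is invertible for $\varphi\in\Aut M$. {\it Define $\chi(\varphi)$ to be the $W$-component of $[J_B(\varphi)]$ in the decomposition of Lemma~\ref{kone}.} That decomposition is natural for inclusions of sets of generators, so new fixed generators do not change $\chi$.

The map $\varphi_B$ is the identity on $k$ and acts on $W$ as $\Lambda^2\bar\varphi$. This gives C1. The Jacobian matrix of a linear automorphism lies in $\GL_n(k)$, and that of an elementary automorphism lies in $\E_n(B)$. This gives C2.

For C3, the matrix $J_B(X_{ij}^b(\lambda x_b))$ differs from $1$ only in the $b$-th column. Its class is thus the class of its $(b,b)$ entry. By F1 this entry is
$$1+\lambda\,\partial_b[[x_i,x_j],x_b]=1-\lambda[x_i,x_j].$$

For C4, the image of $u$ in $B$ is $u_2\in W$. Let $v\in B^n$ be its column of derivatives, so that $xv=u_2$. By F1, $\partial[u,x_b]=vx_b-e_bu_2$, whence
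$$J_B(1+\ad u)=(1+vx)\cdot(1-u_2)1_n.$$
Elementary operations reduce $\left(\begin{smallmatrix}1_n&-v\\x&1\end{smallmatrix}\right)$ both to $\mathrm{diag}(1+vx,1)$ and to $\mathrm{diag}(1_n,1+xv)$. So $[1+vx]=[1+u_2]$, and $\chi(1+\ad u)=u_2-nu_2$.

For C5, an element $s\in H_3$ changes each generator by terms of degree at least four. The entries of $J_B(s)-1$ therefore lie in degrees at least three, where $B$ and $R$ coincide. So the $r$-th column of $J_B(s)$ is $e_r$, and its class is that of the block obtained by deleting the $r$-th row and column. This block has entries in the subring $B_r$ generated by $x_1,\ldots,x_r$, which is our ring $B$ for $r$ generators. It is invertible over $B_r$, being invertible modulo the square-zero ideal $\Lambda^2V_r$. Lemma~\ref{kone} for $B_r$ now gives $\chi(s)\in\Lambda^2V_r$.
\end{proof}

\begin{rk}
Once the elements $1+x_i$ of $B$ are inverted, $1+[x_i,x_j]$ becomes the commutator of the units $1+x_i$ and $1+x_j$, and dies in $\K_1$. This is why the invariant is seen neither in nilpotent quotients nor for free metabelian groups.
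\end{rk}

\begin{rk}
Let $k$ be a field and $n\geq3$. The formula in part a) of the Main Theorem also defines an automorphism of the free metabelian associative algebra $A/C^2$, with inverse $x_1\mapsto x_1-[x_1,[x_2,x_3]]$. It does not lift to any automorphism of $A$. Indeed, the derivatives of $C^2$ vanish in $B$, so the Jacobian matrix of a lift would be a preimage of $J_B(X_{23}^1(-x_1))$ in $\GL_n(A)$. Since $\K_1(A)=k^\times$~\cite{Ge}, this contradicts C3.
\end{rk}

\begin{thebibliography}{99}

\bibitem{BM} S.~Bachmuth, H.~Y.~Mochizuki, {\it $\Aut(F)\to\Aut(F/F'')$ is surjective for free group $F$ of rank $\geq4$}, Trans. Amer. Math. Soc. {\bf292} (1985), 81--101.

\bibitem{BN} Yu.~Bahturin, S.~Nabiyev, {\it Automorphisms and derivations of abelian extensions of some Lie algebras}, Abh. Math. Sem. Univ. Hamburg {\bf62} (1992), 43--57.

\bibitem{BD} R.~M.~Bryant, V.~Drensky, {\it Dense subgroups of the automorphism groups of free algebras}, Canad. J. Math. {\bf45} (1993), 1135--1154.

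\bibitem{BGLM} R.~M.~Bryant, C.~K.~Gupta, F.~Levin, H.~Y.~Mochizuki, {\it Non-tame automorphisms of free nilpotent groups}, Comm. Algebra {\bf18} (1990), 3619--3631.

\bibitem{Co} P.~M.~Cohn, {\it Subalgebras of free associative algebras}, Proc. London Math. Soc. (3) {\bf14} (1964), 618--632.

\bibitem{Ge} S.~M.~Gersten, {\it Whitehead groups of free associative algebras}, Bull. Amer. Math. Soc. {\bf71} (1965), 157--159.

\bibitem{vdK} W.~van der Kallen, {\it Another presentation for Steinberg groups}, Indag. Math. {\bf39} (1977), 304--312.

\bibitem{La} A.~Lavrenov, {\it A local--global principle for symplectic $\K_2$}, arXiv:1606.06548.

\bibitem{Qu} D.~Quillen, {\it Higher algebraic $K$-theory. I}, Lecture Notes in Math. {\bf341}, Springer, 1973, 85--147.

\bibitem{Ro} V.~A.~Roman'kov, {\it The automorphism groups of free metabelian groups} (Russian), in: Questions on pure and applied algebra, Novosibirsk, 1985.

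\bibitem{Sh} A.~L.~Shmel'kin, {\it Wreath products of Lie algebras and their application in the theory of groups}, Trudy Moskov. Mat. Obshch. {\bf29} (1973), 247--260.

\bibitem{Su} A.~A.~Suslin, {\it On the structure of the special linear group over polynomial rings}, Math. USSR Izv. {\bf11} (1977), 221--238.

\bibitem{Tu} M.~S.~Tulenbaev, {\it The Steinberg group of a polynomial ring}, Math. USSR Sb. {\bf45} (1983), 139--154.

\bibitem{U1} U.~Umirbaev, {\it Automorphisms of free metabelian Lie algebras, I}, arXiv preprint, 2024.

\bibitem{U2} U.~Umirbaev, {\it Automorphisms of free metabelian Lie algebras, II}, arXiv preprint, 2024.

\bibitem{VS} L.~N.~Vaserstein, A.~A.~Suslin, {\it Serre's problem on projective modules over polynomial rings, and algebraic $K$-theory}, Math. USSR Izv. {\bf10} (1976), 937--1001.

\bibitem{VZ} N.~Vavilov, Z.~Zhang, {\it Commutators of relative and unrelative elementary groups, revisited}, Zap. Nauchn. Sem. POMI {\bf485} (2019), 58--71.

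\end{thebibliography}

\end{document}
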